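\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\re}{\mathbf{R}}
\newcommand{\ze}{\mathbf{Z}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\esp}{\mathbf{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{On strict positivity and compact support for the stochastic heat equation with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give necessary and sufficient conditions for strict positivity, and for the compact support property, of the stochastic heat equation with transport noise of critical strength (Kraichnan's model without molecular diffusivity). The noise is any isotropic, divergence free Gaussian field of finite variance which is white in time. If $b$ is its structure function, solutions keep a compact support if and only if $\int_0^1(b(r)/r)^{2/3}\,dr/r<\infty$. They become strictly positive if and only if this integral diverges and $\int_0^1 r\,dr/b(r)<\infty$. For power law spectra, positivity holds exactly when the H\"older exponent is at most $1/2$. The proof combines a replica computation with a multiscale selection of trajectories.
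\end{abstract}

Mueller \cite{Mu} showed that the heat equation in a white noise potential turns non-negative data into strictly positive solutions. Moreno Flores \cite{MF} obtained this from directed polymers, by controlling the overlap of two replicas. When the noise coefficient is $u^\gamma$ with $\gamma<1$, supports stay compact instead \cite{MP}. Deciding between these two behaviours is a basic question about a parabolic SPDE.

A Gaussian field can also enter the heat equation linearly as a velocity. The delicate case is the one where the Laplacian is exactly the It\^o correction, so that no parabolicity is left over. This is Kraichnan's model of turbulent advection \cite{Kr}. The mean solution is still given by the heat kernel. For a smooth velocity, however, each realization is carried by a flow of diffeomorphisms, and its support grows linearly \cite{CSS1,CSS2,SS}.

For a velocity with H\"older exponent $\alpha<1$, a given realization of the noise leaves the trajectories random \cite{BGK,LR1,LR2}. The solution is then the endpoint density of a random path measure, as for a polymer, and it has many parabolic features. For every $\alpha\in(0,1)$ it dissipates energy, gains regularity, and turns a point mass into a square integrable density \cite{Ro,GGM,DGP}. These results are proved through the motion of two particles. The support depends on the motion of infinitely many and, to our knowledge, has not been determined. We show that there is a further transition, at $\alpha=1/2$, and we locate it for every spectrum.

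\section{Results}

Let $d\geq2$ and let $F$ be a finite, rotation invariant measure on $\re^d\setminus\{0\}$. Let $W$ be the centered Gaussian vector field with
\[
\esp\,W(t,x)\otimes W(s,y)=(t\wedge s)\,Q(x-y),\qquad Q(z)=\int\cos(k\cdot z)\Big(\Id-\frac{k\otimes k}{|k|^2}\Big)F(dk).
\]
We choose the unit of time so that $Q(0)=\Id$, and consider the It\^o equation
\begin{equation}\label{she}
du=\tfrac12\Delta u\,dt-\nabla u\cdot dW,\qquad u(0)=u_0\in L^2(\re^d).
\end{equation}
Its formal Stratonovich version is $du+\nabla u\circ dW=0$. Set
\[
b(r)=\int\min(1,r^2|k|^2)\,F(dk),\qquad S=\int_0^1\Big(\frac{b(r)}{r}\Big)^{2/3}\frac{dr}{r}.
\]
By Lemma \ref{ell} below, $b(|z|)$ is comparable to $\esp|W(1,z)-W(1,0)|^2$.

\begin{theorem}\label{main}
$a)$ Suppose $S<\infty$. There is $C<\infty$ with the following property. For all $\rho,T>0$ there is a random $R$ such that every solution with $u_0$ supported in $\{|x|\leq\rho\}$ is supported in $\{|x|\leq R\}$ at all times $t\leq T$, and
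\[
\p\big[R>C(1+\rho+T)+a\big]\leq 2d\,e^{-a^2/(CT)},\qquad a>0.
\]

\noindent$b)$ Suppose $S=\infty$. For every non-zero $u_0\geq0$, every $t>0$ and every Borel set $E$ of positive measure,
\[
\p\Big[\int_E u(t,x)\,dx>0\Big]=1.
\]
In particular, the support of $u(t)$ is almost surely $\re^d$.

\noindent$c)$ The strict positivity property
\begin{equation}\label{pos}
\p\big[\text{for all $t>0$ and all non-zero $u_0\geq0$, }\ u(t,x)>0\text{ for a.e. }x\big]=1
\end{equation}
holds if and only if
\begin{equation}\label{crit}
S=\infty\qquad\text{and}\qquad\int_0^1\frac{r\,dr}{b(r)}<\infty.
\end{equation}
In that case, for each $t>0$, the fundamental solution is almost surely a function on $\re^d\times\re^d$, and it is strictly positive almost everywhere.
\end{theorem}

\begin{remark}\rm
\begin{enumerate}
\item Kraichnan's spectrum $F(dk)\propto(1+|k|^2)^{-d/2-\alpha}dk$, $0<\alpha<1$, has $b(r)\asymp r^{2\alpha}$ near $0$. Solutions are strictly positive for $\alpha\leq1/2$. For $\alpha>1/2$, which includes the value $\alpha=2/3$ corresponding to Richardson's law, they keep a compact support although trajectories split.

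\item The condition $S<\infty$ is equivalent to $\sum_{j\geq0}\big(2^jF(2^j\leq|k|<2^{j+1})\big)^{2/3}<\infty$. This is Besov regularity $B^{1/2}_{2,4/3}$, which is stronger than $H^{1/2}$. If $b(r)\asymp r\,|\log r|^{-q}$, supports stay compact exactly when $q>3/2$, whereas $H^{1/2}$ corresponds to $q>1$.

\item Neither condition in \eqref{crit} implies the other. Let $F$ give mass proportional to $1/k_n$ to the sphere of radius $k_n$, where $k_{n+1}=e^{k_n}$. Then both integrals diverge. The solution started from the indicator of a ball remains the indicator of a set of the same volume, and this set is dense in $\re^d$.

\item The exponent $2/3$ has a simple heuristic origin. Suppose that small scales let the front advance at speed $v$. A detour of width $r$ and duration $\tau$ loses a distance $r^2/(v\tau)$, and the better of two detours gains $\sqrt{b(r)\tau}$. Optimizing in $\tau$ adds a multiple of $(b(r)/r)^{2/3}$ to $v^{2/3}$. The same balance underlies the $4/3$ law of Kerstein and Ashurst \cite{KA} and the matching theorem of Leighton and Shor \cite{LS}.

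\item Some tools are borrowed. The Lyapunov function in $a)$ is modelled on the Parisi recursion for spin glasses (see \cite{Gu}). Selecting the leading particle of a pair is the method of \cite{CSS1,SS} for smooth flows, and measures of finite energy are used for such flows in \cite{DKK}. The link between splitting and the two-point motion is due to \cite{LR1}. For power laws, the existence of the density in $c)$ is in \cite{DGP}, and weighted functional inequalities for the two-point equation are used in \cite{Ro}.

\item Positivity in \eqref{pos} is for almost every $x$. We make no claim about continuity or negative moments.
\end{enumerate}
\end{remark}

\noindent Section \ref{pre} collects known facts and Section \ref{proof} proves Theorem \ref{main}. Three constructions needed for part $b)$ are carried out in the appendix.

\section{Some preliminaries}\label{pre}

\subsection{The flow of Le Jan and Raimond}

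We use the following well-posedness result; see \cite[Theorem 3.2]{LR1} and \cite{LR2,GGM,DGP}.

\begin{theorem}[Le Jan--Raimond]\label{LJR}
Equation \eqref{she} has a unique weak solution which is adapted to $W$ and bounded in $L^2(\Omega\times\re^d)$. The solution started at time $s$ is $K_{s,t}u_0$, and has a version weakly continuous in $t$. Here $K_{s,t}$ is a random positive linear operator which preserves integrals and the constant function $1$, and depends only on the increments of $W$ in $[s,t]$. For $r<s<t$ we have $K_{r,t}=K_{s,t}K_{r,s}$ almost surely. The law of $K$ is invariant under translations of space and time.
\end{theorem}

We identify densities with measures. By monotone convergence, $\mu\ll\nu$ implies $K_{s,t}\mu\ll K_{s,t}\nu$. The formula $\pi_t(E\times E')=\int_{E'}K_{0,t}\mathbf 1_E$ defines a random measure on $\re^d\times\re^d$ with Lebesgue marginals. This is the fundamental solution.

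Let $u_0$ be a bounded probability density with compact support. Let $\Psi\in C^2((\re^d)^n)$ have derivatives of at most exponential growth. Since $\esp u(t)$ solves the heat equation, it has Gaussian tails, and It\^o's formula shows that
\begin{equation}\label{mart}
\int\Psi\,u(t)^{\otimes n}-\int_0^t\!\!\int\LL_n\Psi\,u(s)^{\otimes n}ds\quad\text{is a martingale,}\qquad \LL_n=\frac12\sum_{i,k}Q(x_i-x_k):\nabla_i\nabla_k .
\end{equation}
On functions of $z=x_1-x_2$, $\LL_2$ acts as $B(z):\nabla^2=\dv(B\nabla\,\cdot\,)$, where $B=\Id-Q$.

Let $W^N$ be the smooth field made of the frequencies $|k|\leq N$ of $W$. Define $Q^N$, $B^N=Q^N(0)-Q^N$ and $b^N$ accordingly, and let $\sigma_N^2=(1-\frac1d)F(|k|>N)$. Then $u^N=\esp[u\,|\,W^N]$ solves \eqref{she} with $W^N$ in place of $W$, and $u^N(t)\to u(t)$ in $L^2(\Omega\times\re^d)$. The method of characteristics \cite{Ku} gives
\begin{equation}\label{char}
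u^N(t,x)=\esp\big[u_0(Y_t)\,\big|\,W^N\big],\qquad dY_s=\widehat W^N(ds,Y_s)+\sigma_N\,d\xi_s,\quad Y_0=x.
\end{equation}
Here $\widehat W^N(s)=W^N(t-s)-W^N(t)$ and $\xi$ is an independent Brownian motion.

\subsection{The structure function}

The function $b$ is bounded and non-decreasing, $b(r)/r^2$ is non-increasing, and $s\mapsto b(\sqrt s)$ is concave.

\begin{lemma}\label{ell}
With constants depending only on $d$, we have $c\,b(|z|)\Id\leq B(z)\leq C\,b(|z|)\Id$. The same holds for $B^N$ and $b^N$.
\end{lemma}

\begin{proof}
By scaling and linearity we may take $F$ uniform on the unit sphere. Then $B$ is continuous, positive definite for $z\neq0$, and tends to a positive multiple of $\Id$ at infinity. For a unit vector $e$, as $z\to0$,
\[
e\cdot B(z)e\sim\tfrac12\int(k\cdot z)^2\big(1-(k\cdot e)^2\big)F(dk)\asymp|z|^2.\qedhere
\]
\end{proof}

Write $\e(r)=b(r)/r$, $r_j=2^{-j}$ and $\e_j=\e(r_j)$. Since $b$ is bounded, $S<\infty$ if and only if $\sum_{j\in\ze}\e_j^{2/3}<\infty$. Define the envelope
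\begin{equation}\label{env}
\bar\e_j=\sup_{i\in\ze}2^{-|i-j|/3}\e_i.
\end{equation}
Rounding $\rho$ up to a dyadic scale shows that
\begin{equation}\label{growth}
\e_i\leq2^{(j-i)/3}a\ \text{ for all }i\leq j\quad\Longrightarrow\quad b(\rho)\leq4\,a\,r_j\,(1+\rho/r_j)^{4/3}\ \text{ for all }\rho>0.
\end{equation}

\section{Proof of Theorem \ref{main}}\label{proof}

Part $a)$ rests on a smooth substitute for $\max_i e\cdot x_i$ whose drift is bounded uniformly in the number of particles.

\begin{lemma}\label{lyap}
Suppose $S<\infty$. There is $C=C(d,F)$ such that, for every $n$ and every unit vector $e$, some smooth function $\Phi$ on $(\re^d)^n$ with bounded Hessian satisfies
\[
\max_ie\cdot x_i-C\leq\Phi\leq2\max_i|x_i|+C,\qquad\sum_i|\nabla_i\Phi|\leq C,\qquad\LL_n\Phi\leq C.
\]
\end{lemma}

\begin{proof}
For $j\geq0$ put
\[
\theta_j=\bar\e_j^{\,1/3},\qquad\lambda_j=\frac1{r_j\theta_j},\qquad R_j=\lambda_jr_j^2=\frac{r_j}{\theta_j}.
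\]
By \eqref{env}, $\sum\theta_j^2<\infty$ and $2^{-1/9}\leq\theta_{j+1}/\theta_j\leq2^{1/9}$. So $\lambda_j$ increases and $R_j$ decreases geometrically, with bounded ratios. Fix $m\geq1$ with $\lambda_m\geq\log n$, and let $\bar R_j=\sum_{i=j}^mR_i\leq CR_j$. With $g_j$ the centered Gaussian density of covariance $r_j^2\Id$, define
\begin{align*}
\phi_m(y)&=\lambda_m^{-1}\log\frac1n\sum_i e^{-\lambda_m|y-x_i|^2/(2R_m)},\\
\phi_j(y)&=\lambda_j^{-1}\log\int e^{\lambda_j\phi_{j+1}(z)}g_j(y-z)\,dz,\qquad1\leq j<m,\\
\Phi&=\lambda_0^{-1}\log\int e^{\lambda_0(\phi_1(y)+e\cdot y)}\,dy.
\end{align*}

\emph{Step 1: the size of $\Phi$.} Keep only the $i$-th term in $\phi_m$. Gaussian integration gives
\[
\phi_1(y)\geq-\frac{|y-x_i|^2}{2\bar R_1}-1-\sum_{j=1}^{m-1}\frac d{2\lambda_j}\log\frac{\bar R_j}{\bar R_{j+1}}.
\]
The sum is bounded, hence $\Phi\geq e\cdot x_i-C$. Next, let $\rho=\max_i|x_i|$. For every unit vector $e'$ we have $\phi_m(y)\leq2\rho+2R_m-2e'\cdot y$. The recursion turns this into $\phi_1(y)\leq2\rho+2\bar R_1-2e'\cdot y$. Taking $e'=y/|y|$ gives $\Phi\leq2\rho+C$.

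\emph{Step 2: the Gibbs measure.} The normalized integrands above define a Markov chain $y_1,\dots,y_m,\iota$, where $\iota\in\{1,\dots,n\}$. We write $\langle\cdot\rangle$ for its expectation and $\|\cdot\|_p$ for the associated norms. Put
\[
y_{m+1}=x_\iota,\qquad q_0=e,\qquad q_j=\frac{y_j-y_{j+1}}{R_j},\qquad\zeta_j=q_j-q_{j-1}\quad(1\leq j\leq m).
\]
We claim that, whatever the positions $x_i$,
\begin{equation}\label{subg}
\big\langle e^{a\cdot\zeta_j}\,\big|\,y_1,\dots,y_{j-1}\big\rangle\leq e^{3\theta_j^2|a|^2},\qquad a\in\re^d.
\end{equation}
Expanding the square in the definition of $\phi_j(y_j-h)$ gives
\[
\big\langle e^{\lambda_jh\cdot q_j}\,\big|\,y_j\big\rangle=\exp\Big\{\lambda_j\Big[\phi_j(y_j-h)-\phi_j(y_j)+\frac{|h|^2}{2R_j}\Big]\Big\}.
\]
By Jensen's inequality, this holds with $\leq$ when $\lambda_j$ is replaced by $\lambda_{j-1}$ on both sides. On the other hand, the density $f$ of $y_j$ given the past satisfies
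\[
\frac{f(y_j-h)}{f(y_j)}=\exp\Big\{\lambda_{j-1}\Big[\phi_j(y_j-h)-\phi_j(y_j)-h\cdot q_{j-1}-\frac{|h|^2}{2R_{j-1}}\Big]\Big\},
\]
where the last term is absent for $j=1$. This ratio has conditional mean $1$. Therefore the conditional mean of $e^{\lambda_{j-1}h\cdot\zeta_j}$ is at most $e^{\lambda_{j-1}|h|^2/R_j}$. As $1/(\lambda_{j-1}R_j)\leq3\theta_j^2$, this is \eqref{subg}.

The variable $\zeta_j$ is a function of $y_1,\dots,y_{j+1}$. We may thus iterate \eqref{subg} along the even indices, and along the odd ones. Since $\sum\theta_j^2<\infty$, we get $\|q_m\|_p\leq C_p$ for all $p<\infty$.

Let $\langle\cdot\rangle^{(2)}_j$ be the expectation over two replicas of the chain which share $y_1,\dots,y_j$ and then evolve independently. For $j\geq1$,
\[
x_\iota=\big(y_j-\bar R_jq_{j-1}\big)-\sum_{i=j}^m\bar R_i\zeta_i.
\]
The bracket is common to both replicas, and $\|\bar R_i\zeta_i\|_p\leq C_pR_i\theta_i=C_pr_i$. Hence
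\begin{equation}\label{close}
\big\langle|x_\iota-x_{\iota'}|^p\big\rangle^{(2)}_j\leq C_p\,r_j^p,\qquad1\leq j\leq m.
\end{equation}

\emph{Step 3: derivatives.} Differentiate in the direction $(\xi_1,\dots,\xi_n)$. Put $P=q_m\cdot\xi_\iota$, $P_0=\langle P\rangle$, $P_j=\langle P\,|\,y_j\rangle$ for $1\leq j\leq m$, and $P_{m+1}=P$. The first derivative of $\Phi$ is $\langle P\rangle$, so $\sum_i|\nabla_i\Phi|\leq\|q_m\|_1\leq C$. Each level of the recursion adds a conditional variance to the second derivative, which therefore equals
\[
-\frac{\langle|\xi_\iota|^2\rangle}{R_m}+\sum_{j=0}^m\lambda_j\langle P_{j+1}^2-P_j^2\rangle
=\Big\langle\lambda_mP^2-\frac{|\xi_\iota|^2}{R_m}\Big\rangle-\sum_{j=0}^m(\lambda_j-\lambda_{j-1})\langle PP'\rangle^{(2)}_j,
\]
with $\lambda_{-1}=0$. In particular the Hessian is bounded.

Translating all the $x_i$ by $h$ adds $e\cdot h$ to $\Phi$. So we may replace $Q$ by $-B$ in $\LL_n\Phi$. The first term on the right side above involves only the diagonal blocks $i=k$, and $B(0)=0$. We are left with
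\[
\LL_n\Phi=\frac12\sum_{j=0}^m(\lambda_j-\lambda_{j-1})\big\langle q_m\cdot B(x_\iota-x_{\iota'})\,q_m'\big\rangle^{(2)}_j.
\]
The term $j=0$ is bounded because $B$ is. For $j\geq1$ we use Lemma \ref{ell}, \eqref{growth} with $a=\bar\e_j$, H\"older's inequality and \eqref{close}. The $j$-th term is at most $C\lambda_j\bar\e_jr_j=C\theta_j^2$, which is summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}-$a)$]
Since $K$ is positive and preserves absolute continuity, it is enough to take $u_0$ uniform on the ball. For $\eta>0$, Lemma \ref{lyap} gives $\LL_ne^{\eta\Phi}\leq C(\eta+\eta^2)e^{\eta\Phi}$. By \eqref{mart}, the process $e^{-C(\eta+\eta^2)t}\int e^{\eta\Phi}u(t)^{\otimes n}$ is a supermartingale. Taking the supremum over rational $t\leq T$,
\[
\p\Big[\sup_t\int e^{\eta\max_ie\cdot x_i}\,u(t)^{\otimes n}>e^{\eta z}\Big]\leq\exp\big\{-\eta\big(z-2\rho-C(1+T)\big)+C\eta^2T\big\}.
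\]
The right side does not depend on $n$. As $n\to\infty$, the integral increases to the supremum of $e^{\eta\, e\cdot x}$ over the support of $u(t)$. We optimize in $\eta$ and let $e$ run over the $2d$ coordinate directions. Weak continuity extends the bound on the support to all $t\leq T$.
\end{proof}

For part $b)$ we steer a small portion of the mass, by repeatedly discarding the rest. From here on, $c$ and $C$ depend only on $d$. Each construction involves finitely many scales $r$, and we fix $N$ so large that
\begin{equation}\label{N}
F(|k|>N)\leq b(r)/32\quad\text{for each of them.}
\end{equation}
The \emph{reference path} $\gamma^{y,w}$ solves $d\gamma=W^N(dt,\gamma)+w\,dt$, $\gamma_0=y$.

A \emph{state} is a point of a measurable space, to which are attached a bounded probability density $\mu$, a position $y\in\re^d$ and a number $\Lambda\geq1$. A \emph{move} of duration $\tau$ produces a random new state, with attributes $\mu',y',\Lambda'$, such that
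\[
\mu'\ll K_{0,\tau}\mu\quad\text{almost surely.}
\]
The new state is a measurable function of the old one, of a parameter $w\in\re^d$, of the noise on $[0,\tau]$ and of independent auxiliary randomness. Successive moves use successive time intervals.

An \emph{$(r,\tau,v)$-rule with constant $A$} is a space of states with a move of duration $\tau$ for each state and each $|w|\leq v$, such that
\begin{enumerate}
\item[(R1)] $\esp y'=y+w\tau$ and $\esp|y'-\gamma^{y,w}_\tau|^2\leq A\,b(r)\,\tau\Lambda$;
\item[(R2)] $\mu$ is supported within distance $Ar\Lambda$ of $y$, and every point is the position of some state with $\Lambda\leq2$;
\item[(R3)] $\tau b(r)\leq Ar^2$ and $v^2\tau^3b(r)\leq Ar^4$;
\item[(R4)] $\esp\Lambda'\leq\Lambda/4+2$.
\end{enumerate}
We also need a version in which a higher speed is available only from some states. Let $M\geq6$ and $0<g\leq r$, and call a state \emph{good} if $\Lambda\leq40M$. A \emph{partial $(r,\tau,v,g)$-rule with constant $M$} has moves for $|w|\leq v$ from all states, and for $|w|\leq v+g/\tau$ from good states. It satisfies (R1)--(R3) with $A=M$, and
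\begin{enumerate}
\item[(R4$'$)] $\esp\Lambda'\leq\Lambda/40+M$.
\end{enumerate}
The next three lemmas are proved in the appendix.

\begin{lemma}\label{debt}
A partial $(r,\tau,v,g)$-rule with constant $M$ yields an $(r,\tau,v+g'/\tau)$-rule, where $g'=g/(1+\log(8M))$. Its constant depends only on $M$ and $d$.
\end{lemma}

\begin{lemma}\label{first}
There are $L$ and $M_1$, depending only on $d$, such that the following holds. If
\begin{equation}\label{G}
b(\rho)\leq4\,b(r)(1+\rho/r)^{4/3}\quad\text{for all }\rho>0,
\end{equation}
then there is a partial $(r,Lr/\e(r),0,r/16)$-rule with constant $M_1$.
\end{lemma}

Together, these two lemmas give a rule of speed $c_0\e(r)$ at any scale satisfying \eqref{G}, where $c_0=c_0(d)\in(0,1)$. The third one adds a coarser scale to an existing rule.

\begin{lemma}\label{next}
There is $M_2=M_2(d)$ and, for each $A$, a number $\delta>0$ such that the following holds. Suppose we have an $(r_*,\tau_*,v)$-rule with constant $A$, and a scale $r$ with $b(r_*)\leq\delta b(r)$ and $c_0\e(r)\leq8v$. Then there is a partial $(r,\tau,v,g)$-rule with constant $M_2$ and
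\[
g/\tau\geq c\,v^{1/3}\e(r)^{2/3}.
\]
\end{lemma}

The point is that $M_2$ and $c$ do not depend on $A$, so the constants do not deteriorate under iteration.

\begin{proof}[Proof of Theorem \ref{main}-$b)$]
Let $A$ be the larger of the constants which Lemma \ref{debt} produces from $M_1$ and $M_2$. Let $\delta$ be given by Lemma \ref{next} for this $A$.

\emph{Step 1: there are rules with constant $A$, with $r$ arbitrarily small and $v$ arbitrarily large.} Suppose first that $(\e_j)$ is unbounded. Then $\e_j=\max_{i\leq j}\e_i$ along a sequence on which $\e_j\to\infty$. These scales satisfy \eqref{G} by \eqref{growth}, and we are done.

Suppose now that $(\e_j)$ is bounded, and call $i$ \emph{dominant} if $\e_i=\bar\e_i$. Dominant scales satisfy \eqref{G}. The supremum in \eqref{env} is attained, and by the triangle inequality it is attained at a dominant index. Hence
\[
\infty=\sum_j\e_j^{2/3}\leq C\sum_{i\ \mathrm{dominant}}\e_i^{2/3}.
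\]
Choose an integer $J$ with $2^{-2J/3}\leq\delta$. The last sum still diverges over some residue class modulo $J$. Pick a finite set of dominant indices in this class, all as large as we wish, over which $\sum\e_i^{2/3}$ is as large as we wish. If $i>j$ belong to this set, then $b(r_i)\leq2^{-2(i-j)/3}b(r_j)\leq\delta b(r_j)$.

We go through the chosen scales from the finest to the coarsest, starting with $v=0$. If $c_0\e(r)>8v$, we discard the current rule and take the rule of speed $c_0\e(r)$ at scale $r$. Otherwise we apply Lemmas \ref{next} and \ref{debt}. In both cases $v^{2/3}$ increases by at least $c\,\e(r)^{2/3}$. This proves the claim.

Note that $r^2/b(r)\to0$ as $r\to0$, since otherwise $b(r)=O(r^2)$ and $S<\infty$. By (R3), $\tau$ is arbitrarily small as well.

\emph{Step 2: $\pi_t$ almost surely has full support.} Fix $x_0,x_1\in\re^d$, $\rho>0$ and $0<s<t/4$. Take a rule from Step 1, and a state at $x_0$ with $\Lambda\leq2$. Perform $n=\lfloor t/\tau\rfloor$ moves, and let $m=\lceil s/\tau\rceil$. In the first $n-m$ moves use $w=0$. In the last $m$ use $w=(x_1-y_{n-m})/(m\tau)$ if this has norm at most $v$, and $w=0$ if not.

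By (R4), $\esp\Lambda_k\leq3$ for all $k$. By (R1), the vectors $y_{k+1}-y_k-w_k\tau$ are martingale differences with second moments at most $C\tau$. So the desired velocity is allowed with probability tending to $1$ as $v\to\infty$. On that event, $y_n-x_1$ has second moment at most $Cm\tau$.

By (R2), $\mu_n$ is supported within $Ar\Lambda_n$ of $y_n$. Given $\mu_n$, the mean of $K_{n\tau,t}\mu_n$ is its heat evolution over a time less than $\tau$. Let $v\to\infty$ and $r,\tau\to0$, and then let $s\to0$. The probability that $K_{n\tau,t}\mu_n$ charges $\{|x-x_1|<\rho\}$ tends to $1$. But $K_{n\tau,t}\mu_n\ll K_{0,t}\mu_0$, and $\mu_0$ is supported in $\{|x-x_0|<\rho\}$ for small $r$. So $\pi_t$ almost surely charges the product of these two balls.

\emph{Step 3: Borel sets.} Let $E_0,E_1$ have positive measure, with density points $x_0,x_1$. Given the noise, sample $(X_0,X_1)$ from $\pi_t$ conditioned on the product of the two balls of Step 2. By translation invariance, for every $z\in\re^d$,
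\[
\p\big[\pi_t(E_0\times E_1)>0\big]=\p\big[\pi_t((E_0-z)\times(E_1-z))>0\big]\geq\p\big[X_0+z\in E_0,\ X_1+z\in E_1\big].
\]
Average over $|z|<\rho$. The average of $\p[X_i+z\notin E_i]$ is at most $C\rho^{-d}\,|\{|x-x_i|<2\rho\}\setminus E_i|$, which tends to $0$ with $\rho$. Thus $\pi_t(E_0\times E_1)>0$ almost surely. Every non-zero $u_0\geq0$ dominates a positive multiple of some such $\mathbf 1_{E_0}$, and $b)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}-$c)$]
\emph{Necessity.} If $S<\infty$, then \eqref{pos} fails by $a)$. Suppose that $\int_0^1r\,dr/b(r)=\infty$. Take two solutions $Y,Y'$ of \eqref{char} with the same $W^N$ and independent Brownian motions. By concavity, $m(s)=\esp|Y_s-Y_s'|^2$ satisfies
\[
m'\leq C\,b(\sqrt m)+2d\sigma_N^2,\qquad m(0)=0.
\]
Osgood's lemma gives $m(t)\to0$ as $N\to\infty$. Therefore $K_{0,t}(\varphi^2)=(K_{0,t}\varphi)^2$ for Lipschitz $\varphi$ of compact support, and by approximation for the indicator of a ball. The solution started from this indicator is thus the indicator of a set of finite volume, and \eqref{pos} fails.

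\emph{Sufficiency.} Assume \eqref{crit}. We first show that $\pi_t$ has a density. For all $r>0$,
\begin{equation}\label{nash}
\|\varphi\|_2^2\leq C\int\min(|z|^2,r^2)|\nabla\varphi|^2dz+Cr^{-d}\|\varphi\|_1^2.
\end{equation}
By scaling it suffices to take $r=1$. Away from the origin, use the Poincar\'e inequality on unit cubes. Near the origin, apply Hardy's inequality $\int\psi^2\leq\frac4{d^2}\int|z|^2|\nabla\psi|^2$ to $\varphi$ times a cutoff function.

The correlation $h_t(z)=\esp\int u^N(t,x)u^N(t,x+z)\,dx$ solves $\partial_th=\dv((\Id-Q^N)\nabla h)$. This equation is smooth and uniformly elliptic, since $F$ has unbounded support. By Lemma \ref{ell},
\[
\Id-Q^N(z)\geq c\,b(|z|)\,\Id\geq c\,\frac{b(r)}{r^2}\min(|z|^2,r^2)\,\Id.
\]
Consider any non-negative solution of mass $1$. Define $r(t)$ so that the last term in \eqref{nash} equals $\frac12\|h_t\|_2^2$. The energy identity and \eqref{nash} give $r'\geq c\,b(r)/r$, hence $\int_0^{r(t)}\rho\,d\rho/b(\rho)\geq ct$. By \eqref{crit}, the semigroup is therefore bounded from $L^1$ to $L^2$ at each positive time, uniformly in $N$. By symmetry it is also bounded from $L^1$ to $L^\infty$. Evaluating $h_t$ at $0$ and letting $N\to\infty$, we obtain
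\[
\esp\|K_{0,t}u_0\|_2^2\leq C(t,F)\,\|u_0\|_1^2.
\]
Apply this to normalized indicators of dyadic cubes. The dyadic approximations of $\pi_t$ in its first variable are then bounded in $L^2(\Omega;L^2_{\rm loc})$. By martingale convergence, $\pi_t$ almost surely has a density $k_{0,t}(x,y)$.

For almost every $(x,y)$, the flow property gives
\[
k_{0,3s}(x,y)=\int k_{2s,3s}(z,y)\,\big(K_{s,2s}\,k_{0,s}(x,\cdot)\big)(z)\,dz.
\]
The functions $k_{0,s}(x,\cdot)$ and $k_{2s,3s}(\cdot,y)$ are probability densities, independent of $K_{s,2s}$. By $b)$ and Fubini's theorem, almost surely $k_{0,3s}>0$ almost everywhere. This proves the last assertion of the theorem, and \eqref{pos} for rational times.

Finally, fix a rational $s>0$. By weak continuity, almost surely $K_{0,t}=K_{s,t}K_{0,s}$ for all $t\geq s$. Also $K_{s,t}1=1$ for all $t\geq s$ simultaneously. Indeed, $1-K_{s,t}\mathbf 1_{\{|x|\leq R\}}$ solves \eqref{she}, takes values in $[0,1]$, and its mean tends to $0$ locally uniformly as $R\to\infty$. By Doob's inequality, its integral against a test function tends to $0$ uniformly on bounded time intervals. Since $u(s)>0$ almost everywhere, $K_{s,t}\min(nu(s),1)$ increases to $1$ as $n\to\infty$. Hence $u(t)>0$ almost everywhere for all $t\geq s$.
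\end{proof}

\section{Appendix: Steering Estimates}

We begin with two elementary facts. The first gives an exact bias by choosing between two options.

\begin{lemma}\label{choice}
Let $Z$ be an integrable random vector with $\esp|e\cdot Z|\geq4g>0$ for all unit vectors $e$. For each $|\xi|\leq g$ there is a unique $a\in\re^d$ such that $\frac12\esp[Z\tanh(a\cdot Z)]=\xi$.
\end{lemma}

\begin{proof}
The function $a\mapsto\frac12\esp\log\cosh(a\cdot Z)-a\cdot\xi$ is strictly convex and at least $g|a|-1$. Take its minimizer. Being unique, it depends measurably on $\xi$ and on the law of $Z$.
\end{proof}

\begin{lemma}\label{gron}
Let $Z=U+\MM$ on $[0,\tau]$, where $\esp|U_t|^2\leq a^2$ and $\MM$ is a continuous martingale started at $0$ with $d\tr\langle\MM\rangle_t\leq Cb(|Z_t|)\,dt$. If $\tau b(r)\leq Mr^2$, then
\[
\esp|\MM_\tau|^2\leq C(M,d)\,b(r)\,\tau\,(1+a^2/r^2).
\]
\end{lemma}

\begin{proof}
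Use $b(\rho)\leq b(r)(1+\rho^2/r^2)$ and Gronwall's inequality.
\end{proof}

By Lemma \ref{ell}, this applies to the martingale part of the difference of two reference paths.

\begin{proof}[Proof of Lemma \ref{debt}]
We record the displacement missed in states which are not good, and make it up later. A new state consists of an old state, with attributes $\mu,x,\Lambda$, and a vector $D$. Its density is $\mu$ and its position is $y=x+D$. Put $a=\log(8M)$.

Let $|w|\leq v+g'/\tau$. If the old state is good, let $\tilde w=w+\tilde D/\tau$, where $\tilde D$ is the projection of $D$ on the centered ball of radius $ag'$. Then $|\tilde w|\leq v+g/\tau$. If it is not good, let $\tilde w$ be the projection of $w$ on the centered ball of radius $v$. Perform the old move with parameter $\tilde w$, and set $D'=D+(w-\tilde w)\tau$. Then $\esp y'=y+w\tau$.

Let $\Theta=e^{|D|/g'}\Lambda$. There are three cases.
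\begin{itemize}
\item The old state is not good. Then $|D'|\leq|D|+g'$ and $\esp\Lambda'\leq\Lambda/20$, so $\esp\Theta'\leq\Theta/4$.
\item It is good and $|D|\geq ag'$. Then $|D'|=|D|-ag'$ and $\esp\Lambda'\leq2M\Lambda$, so $\esp\Theta'\leq\Theta/4$.
\item It is good and $|D|<ag'$. Then $D'=0$, so $\esp\Theta'\leq\Theta/4+M$.
\end{itemize}
Hence the number $1+\Theta/M$, which we attach to the new state, satisfies (R4).

Write $\gamma_t^{x,\tilde w}-\gamma_t^{y,w}=-D+(\tilde w-w)t+\MM_t$. Then
\[
y'-\gamma^{y,w}_\tau=\big(x'-\gamma^{x,\tilde w}_\tau\big)+\MM_\tau.
\]
Since $|\tilde w-w|\tau\leq g\leq r$, Lemma \ref{gron} gives $\esp|\MM_\tau|^2\leq C(M,d)\,b(r)\tau\Theta$. This proves (R1). Condition (R2) follows from $|D|\leq r\Theta$, and from taking $D=0$ for its second part. Condition (R3) follows from $(v+g'/\tau)\tau\leq v\tau+r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{first}]
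Let $\Gamma=b(r)/r^2$ and $\tau=L/\Gamma$, with $L\geq1$ to be chosen. The constants $c,C$ below do not depend on $L$.

\emph{Step 1: an energy.} By isotropy, $B(z)z=B_\parallel(|z|)\,z$ for a scalar function $B_\parallel\asymp b$. Since $\dv B=0$, we have $\rho B_\parallel'+d\,B_\parallel=\tr B$ in the sense of distributions. So $B_\parallel$ is $C^1$ on $(0,\infty)$. Take a smooth non-increasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
f(z)=\Gamma r\int_{|z|}^\infty\frac{\chi(\rho/r)}{B_\parallel(\rho)}\,d\rho,\qquad\EE(\mu)=\iint f(x-x')\,\mu(dx)\mu(dx').
\]
For $\rho\leq2r$ we have $B_\parallel(\rho)\geq c\Gamma\rho^2$. Hence, for $z\neq0$,
\[
0\leq f(z)\leq\frac{Cr}{|z|},\qquad\dv(B\nabla f)=-\Gamma r\dv\Big(\chi(|z|/r)\frac z{|z|}\Big)\leq\Gamma\Big(C-\frac r{|z|}\Big).
\]

The states will be the bounded probability densities $\mu$ supported in a cube of side $r$. The position $y$ is the barycenter. We set $\Lambda=1+(\EE(\mu)/C_1)^p$, where $p=1/(d+2)$ and $C_1=C_1(d)$ bounds the energy of the uniform law on such a cube. Then (R2) holds.

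Let $\mu_t=K_{0,t}\mu$. Let $Z_t$ have the law of $x-x'$ under $\esp[\mu_t\otimes\mu_t]$; its density is at most $\|\mu\|_\infty$. By \eqref{mart},
\begin{equation}\label{drift}
\esp f(Z_t)-\esp f(Z_s)\leq\Gamma\int_s^t\Big(C-\esp\frac r{|Z_{s'}|}\Big)ds'.
\end{equation}
To justify this at the singularity, insert the factor $1-\chi(\rho/\eta)$ in the integral defining $f$. The resulting function is $C^2$, and the error is $O(\eta^{d-1})$ because the density is bounded. Since $f\leq Cr/|z|$, we deduce
\begin{equation}\label{decay}
\esp\,\EE(\mu_t)\leq e^{-c\Gamma t}\EE(\mu)+C.
\end{equation}

\emph{Step 2: the mass spreads in every direction.} Suppose $\EE(\mu)\leq e^{cL/2}$, with $c$ from \eqref{decay}. We claim that, for $L$ large,
\begin{equation}\label{spread}
\esp|e\cdot Z_\tau|\geq r/4\quad\text{for all unit vectors }e.
\end{equation}
By \eqref{decay} and \eqref{drift}, the average of $\esp[r/|Z_t|]$ over $t\in[\tau/2,\tau]$ is at most $C$. So the average of $\p[|Z_t|<c'r]$ is at most $1/4$, for some $c'=c'(d)>0$.

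Let $\varphi(z)=\sqrt{r^2+(e\cdot z)^2}$. Then $B:\nabla^2\varphi$ is non-negative, and is at least $c\Gamma r$ where $|z|\geq c'r$ and $|e\cdot z|\leq r$. If \eqref{spread} fails, then $\esp\varphi(Z_t)\leq\esp\varphi(Z_\tau)<5r/4$ for $t\leq\tau$. This forces $\p[|e\cdot Z_t|>r]\leq2/3$. By \eqref{mart} we then have $\esp\varphi(Z_\tau)\geq r+cLr$, a contradiction for large $L$.

\emph{Step 3: it does not spread too much.} For $|w|\leq\Gamma r$, let
\[
m(t)=1+r^{-2}\,\esp\int|x-\gamma_t^{y,w}|^2\mu_t(dx).
\]
The variance of $W(1,x)-W^N(1,\gamma)$ is at most $Cb(|x-\gamma|)+Cb(r)$, by \eqref{N}. It\^o's formula, \eqref{G} and Jensen's inequality give $m'\leq C\Gamma m^{2/3}$. Hence
\begin{equation}\label{poly}
m(\tau)\leq CL^3.
\end{equation}

\emph{Step 4: the move.} If $w=0$, put $a=0$. If $|w|\tau\leq r/16$ and \eqref{spread} holds, take $a$ from Lemma \ref{choice} with $Z=Z_\tau$ and $\xi=w\tau$. Define
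\[
\nu(dx)=\Big(1+\int\tanh\big(a\cdot(x-x')\big)\mu_\tau(dx')\Big)\mu_\tau(dx).
\]
By antisymmetry, $\nu$ is a probability measure and $\esp\int x\,\nu(dx)=y+w\tau$. Also $\nu\leq2\mu_\tau$. Tile $\re^d$ by cubes $G$ of side $r$. Choose one with probability $\nu(G)$, and let $\mu'=\nu(\,\cdot\,|\,G)$. Then $\esp y'=y+w\tau$ and, by \eqref{poly},
\[
\esp|y'-\gamma_\tau^{y,w}|^2\leq CL^3r^2\leq CL^3b(r)\tau.
\]

Let $\EE_G$ be the energy of the restriction of $\nu$ to $G$, and $\omega_G=1+r^{-2}\mathrm{dist}(\gamma^{y,w}_\tau,G)^2$. Since $1-2p=dp$, H\"older's inequality gives
\[
\esp\big[\EE(\mu')^p\,\big|\,W\big]=\sum_G\EE_G^{\,p}\,\nu(G)^{1-2p}\leq\Big(\sum_G\EE_G\Big)^p\Big(\sum_G\nu(G)\omega_G\Big)^{1-2p}\Big(\sum_G\omega_G^{-d}\Big)^p.
\]
The first sum is at most $4\EE(\mu_\tau)$ and the last is at most $C$. Take expectations and use \eqref{decay} and \eqref{poly}:
\[
\esp\Lambda'\leq CL^3e^{-cpL}\Lambda+CL^3.
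\]
Put $M_1=CL^3$ with $C$ large. Finally choose $L$ so large that Step 2 applies, that $CL^3e^{-cpL}\leq1/40$, and that $\Lambda\leq40M_1$ implies $\EE(\mu)\leq e^{cL/2}$. This is possible because $M_1$ is polynomial in $L$. All the conditions of a partial rule now hold.
\end{proof}

\begin{proof}[Proof of Lemma \ref{next}]
We keep the old states. Write
\[
\e=\e(r),\qquad\kappa=(\e/v)^{1/3}\leq C,\qquad\tau_1=rv^{-2/3}\e^{-1/3}.
\]
Since $b(\rho)/\rho^2$ is non-increasing, $r_*^2\leq\delta r^2$. By (R3),
\[
v^2\tau_*^3\leq Ar_*^4/b(r_*)\leq A\delta r^4/b(r)=A\delta v^2\tau_1^3.
\]
For small $\delta$ we thus have $\tau_*\leq\tau_1$ and $Ar_*\leq r$. The latter gives (R2).

Let $H=H(d)\geq4$ be chosen below. Take $\tau=n\tau_*\in[H\tau_1,2H\tau_1]$ with $n$ even, so that $n\geq4$. Put
\[
\theta=\frac r{v\tau}\leq\frac\kappa H,\qquad\beta=\frac{\tau b(r)}{r^2}\in[H\kappa^2,2H\kappa^2],\qquad\ell=r\min(1,\sqrt\beta).
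\]
Then $r\theta\leq C\ell/H$. Step 2 provides a constant $c_1=c_1(d)\in(0,1]$ which does not depend on $H$. We fix $H$ so that $r\theta\leq c_1\ell$, and we set $g=c_1\ell$. Then $\theta\leq1$, condition (R3) holds with a constant depending only on $d$, and
\[
g/\tau\geq c\,r\kappa/\tau_1=c\,v^{1/3}\e^{2/3}.
\]

\emph{Step 1: two detours.} Start from a good state, and let $|w|\leq v+g/\tau$. Let $\bar w$ be the projection of $w$ on the centered ball of radius $v(1-\theta^2)$. Let $e^\perp$ be a unit vector orthogonal to $w$. Then
\begin{equation}\label{cost}
|\bar w\pm v\theta e^\perp|\leq v,\qquad|w-\bar w|\tau\leq g+v\theta^2\tau=g+r\theta\leq2c_1\ell.
\end{equation}
For each sign, perform $n/2$ old moves with parameter $\bar w\pm v\theta e^\perp$, followed by $n/2$ with parameter $\bar w\mp v\theta e^\perp$. Both runs use the same $W$. By (R4), $\esp\Lambda_k^\pm\leq4^{-k}\Lambda+3$.

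Let $\gamma^\pm$ follow the reference path of the current move, and jump to the new position $y_k^\pm$ at time $k\tau_*$. These processes are adapted, and
\begin{equation}\label{tent}
\gamma_t^\pm=y+\bar wt\pm\frac r\tau\min(t,\tau-t)\,e^\perp+\int_0^tW^N(ds,\gamma_s^\pm)+J_t^\pm,
\end{equation}
where $J^\pm$ is the sum of the jumps. By (R1), the jumps are martingale differences along the times $k\tau_*$. Doob's inequality gives
\begin{equation}\label{jumps}
\esp\sup_{t\leq\tau}|J_t^\pm|^2\leq16A\,b(r_*)\,\tau\Lambda\leq\eta\,\ell^2\Lambda.
\end{equation}
Here $\eta\leq1$ can be made as small as we wish by decreasing $\delta$, since $b(r)\tau=\max(1,\beta)\,\ell^2$ and $\beta$ is bounded.

\emph{Step 2: the endpoints differ.} Let $Z=\gamma^+-\gamma^-$. We claim that
\begin{equation}\label{anti}
\esp|e\cdot Z_\tau|\geq8c_1\ell\quad\text{for all unit vectors }e.
\end{equation}
Write $Z_t=\frac{2r}\tau\min(t,\tau-t)e^\perp+\MM_t+J_t$, where $J=J^+-J^-$ and $d\langle\MM\rangle_t=2B^N(Z_t)\,dt$. Let $V=\tr\langle\MM\rangle_\tau$.

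If $\sup|\MM|$ and $\sup|J|$ are both at most $r/8$, then $|Z_t|\geq r/4$ on $[\tau/4,3\tau/4]$. By \eqref{N}, $b^N(|Z_t|)\geq b(r)/32$ there. In that case $V>c_2b(r)\tau\geq c_2\ell^2$, for some $c_2=c_2(d)\leq1/256$. Stopping $\MM$ when the trace of its bracket exceeds $c_2\ell^2$, we also find
\[
\p\big[\sup|\MM|>r/8,\ V\leq c_2\ell^2\big]\leq64c_2\leq1/4.
\]
The state is good, so \eqref{jumps} gives $\p[\sup|J|>r/8]\leq1/4$ once $\eta M_2$ is small. Therefore $\p[V>c_2\ell^2]\geq1/2$.

By Lemma \ref{ell}, it follows that $\langle e\cdot\MM\rangle_\tau\geq c\ell^2$ with probability at least $1/2$. Stop $e\cdot\MM$ when its bracket reaches this value, or at time $\tau$, and call the result $U$. Then $\esp U^2\geq c\ell^2/2$ and $\esp U^4\leq C\ell^4$. By optional stopping and H\"older's inequality,
\[
\esp|e\cdot\MM_\tau|\geq\esp|U|\geq(\esp U^2)^{3/2}(\esp U^4)^{-1/2}\geq9c_1\ell.
\]
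This defines $c_1$, in terms of $d$ only. If $\eta M_2$ is small, then $\esp|J_\tau|\leq c_1\ell$, and \eqref{anti} follows.

\emph{Step 3: the move.} By \eqref{cost} and \eqref{anti}, Lemma \ref{choice} applies to $Z_\tau=y_n^+-y_n^-$ and $\xi=(w-\bar w)\tau$. Select the final state of the run $\pm$ with probability $\frac12(1\pm\tanh(a\cdot Z_\tau))$. Since $\esp y_n^\pm=y+\bar w\tau$, we obtain $\esp y'=y+w\tau$. The flow property gives $\mu'\ll K_{0,\tau}\mu$. Moreover,
\[
\esp\Lambda'\leq\esp\Lambda_n^++\esp\Lambda_n^-\leq\Lambda/40+6,
\]
which is (R4$'$).

Apply Lemma \ref{gron} to $\gamma^\pm-\gamma^{y,w}$, using \eqref{tent} and \eqref{jumps}. The continuous martingale part has second moment at most $Cb(r)\tau\Lambda$. At time $\tau$ the detour term vanishes, and the other two terms have second moments at most $4\ell^2\Lambda\leq4b(r)\tau\Lambda$. Summing over the two signs,
\[
\esp|y'-\gamma_\tau^{y,w}|^2\leq C\,b(r)\,\tau\Lambda.
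\]

From a state which is not good, and for $|w|\leq v$, we simply perform $n$ old moves with parameter $w$. Then $\esp y'=y+w\tau$. The bound \eqref{jumps} and the last two estimates hold as before, since they did not use that the state is good.

These estimates used only $\eta\leq1$. So they determine $M_2$ in terms of $d$ alone. We then choose $\eta$ small enough for Step 2, and finally $\delta$ in terms of $\eta$ and $A$.
\end{proof}

\end{document}
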